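\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\Real}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\ii}{\mathrm i}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Uniqueness for the director-field equations]{The threshold for uniqueness of conservative solutions for the director-field equations}
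\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that conservative solutions of the one-dimensional director-field equations of nematic liquid crystals, from which the Hunter--Saxton equation is derived, fail to be unique whenever the splay and twist constants differ. There are arbitrarily small initial data, of class $C^{1,\alpha}$ for all $\alpha<\frac13$, with a continuum of conservative solutions of the same class, each a limit of smooth solutions. The exponent is sharp: for data of class $C^{1,1/3}$ the energy inequality alone singles out one weak solution, until waves break or strict hyperbolicity is lost.
\end{abstract}
\maketitle

\section{Introduction}

Plane waves in the director field $\mathbf n=(\cos\vp,\sin\vp\cos\psi,\sin\vp\sin\psi)$ of a nematic liquid crystal with rotational inertia are governed by the system \cite{AH}
\begin{subequations}\label{sys}
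\begin{align}
\vp_{tt}-(a^2\vp_x)_x&=-aa'\vp_x^2+qq'(\psi_t^2-b^2\psi_x^2)-q^2bb'\psi_x^2,\label{sys1}\\
(q^2\psi_t)_t-(q^2b^2\psi_x)_x&=0.\label{sys2}
\end{align}
\end{subequations}
Here $q=\sin\vp$, and the speeds of splay and twist waves are given by
\[
a^2=K_1\sin^2\vp+K_3\cos^2\vp,\qquad b^2=K_2\sin^2\vp+K_3\cos^2\vp,
\]
where $K_1,K_2,K_3>0$ are the splay, twist, and bend constants. For constant $\psi$ one obtains the variational wave equation $\vp_{tt}=a(a\vp_x)_x$. Its weakly nonlinear limit is the Hunter--Saxton equation $(u_t+uu_x)_x=\frac12u_x^2$, see \cite{HS}.

Smooth solutions can break in finite time \cite{GHZ}. They are continued as conservative solutions by requiring that the energy of each family of waves satisfies its balance law. Grunert and Holden \cite{GH} proved that this requirement determines the solution of the Hunter--Saxton equation. The same holds for the variational wave equation, by Bressan, Chen, and Zhang \cite{BCZ}, and for more general scalar equations \cite{CCDS}. It also holds for the full system when $K_1=K_2$, by Cai, Chen, and Du \cite{CCD}. These results cover data of finite energy, and they are complemented by existence theorems \cite{BZ,CZZ,ZZ10} and Lipschitz metrics \cite{BC,BHR,CCS}.

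In all these cases there are at most two families of characteristics. Nematics typically have $K_2<K_1$, and then there are four. In this case Zhang and Zheng \cite{ZZ12} constructed conservative solutions, assuming that the director stays away from the poles $q=0$. To our knowledge their uniqueness has remained open. The classical energy method \cite{HKM} applies in $H^s$ with $s>\frac32$, which on the H\"older scale requires $C^{1,\alpha}$ with $\alpha>\frac12$.

We answer the uniqueness question in the negative, and we find the exact H\"older regularity at which uniqueness is lost (Theorems~\ref{thm:unique} and~\ref{thm:non}):

\smallskip
\noindent{\em Let $K_1\ne K_2$. For finite-energy data of class $C^{1,1/3}$ the conservative solution of \eqref{sys} is unique until waves break or the director approaches a pole. On the other hand, there are arbitrarily small, compactly supported perturbations of a constant state, of class $C^{1,\alpha}$ for every $\alpha<\frac13$, that have a continuum of conservative solutions.}
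\smallskip

Thus the assumption $K_1=K_2$ in \cite{CCD} cannot be relaxed at all. The failure has nothing to do with wave breaking or with the poles. Our solutions are continuously differentiable on any prescribed time interval, and each is a $C^1$ limit of smooth solutions. Hence no condition that holds for smooth solutions and is closed under $C^1$ convergence can distinguish between them. In this respect they differ from the continuous solutions of systems of conservation laws obtained by convex integration in \cite{CVY}.

The mechanism can be described heuristically as follows. A splay wave and two twist waves form a resonant triad in the sense of \cite{JMR,MR}. When three such packets, with gradients of size $\eps$, collide, they exchange an amount of energy proportional to $\eps^3\cos\vt$, where $\vt$ is their relative phase. As in the Hunter--Saxton equation, the energy acts as a force on $\vp$. The exchange therefore alters the wave speeds and displaces later packets by an amount of order $\eps^3$. If these have frequency $N\approx\eps^{-3}$, their relative phase changes by order one. We arrange collisions at times $\tau_n\downarrow0$ so that
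\begin{equation}\label{rec:intro}
|\vt_n|\approx\frac\pi2(1-\cos\vt_{n+1}).
\end{equation}
Each phase is determined by the previous collision, but there is no first collision. Both $\vt_n\approx0$ and $|\vt_n|\approx\pi$ are then compatible with the same data. The relation $\eps\approx N^{-1/3}$ explains the exponent. A different cascade from small to large scales has been used for the Navier--Stokes equations in \cite{CP}.

The main obstacle is that the packets generate a mean field of size $\eps^2$. This is much larger than the effect we want to detect, and it would destroy the resonance. We cancel it by a non-oscillating twist. To keep this cancellation at every collision, we prescribe the packets on the line $x=0$ and solve \eqref{sys} with $x$ as the evolution variable.

For the uniqueness proof we measure the differences of the waves and of their energy densities in a negative H\"older norm. Products of waves from different families are integrated by parts, as in compensated compactness \cite{T}. Triple products lose a logarithm at the exponent $\frac13$, by a count familiar from Onsager's conjecture \cite{CET}. The loss is absorbed by a large parameter, in the manner of Yudovich \cite{Y}. Uniqueness after wave breaking for smooth data is not decided here.

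\section{Background}

This section fixes the notion of solution and collects the basic identities. Throughout, $K_1\neq K_2$. We write $C^\alpha$ for the bounded H\"older continuous functions. Introduce
\[
w_1=\tfrac12(\vp_t-a\vp_x),\quad w_2=\tfrac12(\vp_t+a\vp_x),\quad
w_3=\tfrac q2(\psi_t-b\psi_x),\quad w_4=\tfrac q2(\psi_t+b\psi_x),
\]
and
\[
(\lambda_1,\lambda_2,\lambda_3,\lambda_4)=(a,-a,b,-b),\qquad
\kappa_i=\frac{\lambda_i'}{\lambda_i},\qquad \rho=\frac ba,\qquad \Gamma=\frac{q'}q+\frac{b'}{2b}.
\]
The four speeds are distinct for $0<\vp<\pi$. The energy is $E(t)=\sum_i\int w_i^2(t,x)\,dx$.

Let $\Pi=4\Gamma w_3w_4-\kappa_3(w_3^2+w_4^2)$. For smooth solutions, \eqref{sys} gives
\begin{equation}\label{diag}
w_{i,t}+\lambda_iw_{i,x}=Q_i,
\end{equation}
where
\begin{align*}
Q_1&=\tfrac12\big(\Pi+\kappa_1(w_1^2-w_2^2)\big),&
Q_3&=\big((1+\rho)w_1+(1-\rho)w_2\big)\big(\tfrac12\kappa_3w_3-\Gamma w_4\big),\\
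Q_2&=\tfrac12\big(\Pi-\kappa_1(w_1^2-w_2^2)\big),&
Q_4&=\big((1-\rho)w_1+(1+\rho)w_2\big)\big(\tfrac12\kappa_3w_4-\Gamma w_3\big).
\end{align*}
Since $\lambda_{i,x}$ equals the linear form $\Lambda_i=\lambda_i'(w_2-w_1)/a$, we also have
\begin{equation}\label{energy}
(w_i^2)_t+(\lambda_iw_i^2)_x=C_i:=2w_iQ_i+\Lambda_iw_i^2.
\end{equation}
Explicitly,
\begin{equation}\label{cubic}
\begin{aligned}
C_1&=w_1\Pi+\kappa_1w_1w_2(w_1-w_2),\\
C_2&=w_2\Pi-\kappa_1w_1w_2(w_1-w_2),\\
C_3&=\kappa_3(w_1+w_2)w_3^2-2\Gamma\big((1+\rho)w_1+(1-\rho)w_2\big)w_3w_4,\\
C_4&=\kappa_3(w_1+w_2)w_4^2-2\Gamma\big((1-\rho)w_1+(1+\rho)w_2\big)w_3w_4.
\end{aligned}
\end{equation}
No cube $w_j^3$ occurs, and $\sum_iC_i=0$ as a polynomial in $w$.

\begin{definition}[Initial data]
The set $\D$ consists of all data $(\vp,\psi,\vp_t,\psi_t)|_{t=0}$ such that $\vp(0),\psi(0)\in H^1_{\rm loc}(\Real)$, $\vp(0)$ takes values in a compact subset of $(0,\pi)$, and $w(0)\in L^2(\Real)$. Data and solutions are of class $C^{1,\alpha}$ if $w\in C^\alpha$.
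\end{definition}

\begin{definition}[Solutions]\label{def:sol}
A continuous pair $(\vp,\psi)$ on $[0,T]\times\Real$ is a weak solution with given data in $\D$ if
\begin{enumerate}
\item $\vp$ takes values in a compact subset of $(0,\pi)$;
\item the first derivatives are weakly continuous from $[0,T]$ into $L^2(\Real)$;
\item \eqref{sys} holds in distributions, and the data are attained.
\end{enumerate}
It is admissible if $E(t)\le E(0)$ for all $t$. It is conservative if $C_i\in L^1_{\rm loc}$ and there are weakly continuous families of finite positive measures $\mu_i(t)$, with absolutely continuous parts $w_i^2(t)\,dx$, such that
\[
\mu_{i,t}+(\lambda_i\mu_i)_x=C_i,\qquad d\mu_i(0)=w_i^2(0)\,dx.
\]
\end{definition}

Summing over $i$ shows that conservative solutions are admissible. One usually adds a restriction on the singular parts of the $\mu_i$, see \cite{BCZ,CCD,GH}. Its form does not matter here. Our uniqueness theorem uses only admissibility, and in our counterexample the singular parts vanish at all times.

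\subsection{On the balance laws for weak solutions}

\begin{lemma}\label{lem:renorm}
Let $\beta(t,w)$ be a $C^1$ function with $\beta_w$ and $\beta_t/(1+|w|)$ bounded. Every weak solution satisfies
\begin{equation}\label{renorm}
\beta(t,w_i)_t+\big(\lambda_i\beta(t,w_i)\big)_x=\beta_t(t,w_i)+\beta_w(t,w_i)Q_i+\Lambda_i\beta(t,w_i)
\end{equation}
in distributions, with trace $\beta(t,w_i(t))$ at every time $t$. If $w$ is bounded, then \eqref{energy} holds, and the solution is conservative with $d\mu_i=w_i^2\,dx$.
\end{lemma}

\begin{proof}
The equations \eqref{sys1}, \eqref{sys2}, $(\vp_x)_t=(\vp_t)_x$, and $(\psi_x)_t=(\psi_t)_x$ have the form $A_t+B_x=Z$ with $A,B\in L^2_{\rm loc}$ and $Z\in L^1_{\rm loc}$. The product rule holds when such an equation is multiplied by a continuous function in $H^1_{\rm loc}$. Multiply them by $1$, $1/q$, $a$, and $qb$, respectively. Adding and subtracting yields $w_{i,t}+(\lambda_iw_i)_x=Q_i+\Lambda_iw_i$.

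Now mollify in $x$. Since $\lambda_{i,x}$ and $w_i$ belong to $L^\infty(0,T;L^2)$, the commutator tends to zero in $L^1_{\rm loc}$ by \cite[Lemma~II.1]{DL}. The chain rule gives \eqref{renorm}. For bounded $w$, take $\beta=w^2$ on its range.
\end{proof}

\subsection{On solutions with bounded derivatives}

\begin{lemma}\label{lem:classical}
Consider data in $\D$ of class $C^{1,\alpha}$, where $0<\alpha\le1$.

(i) Any weak solution with bounded $w$ satisfies $\norm{w}_{C^\alpha([0,T]\times\Real)}\le C\norm{w(0)}_{C^\alpha}$. The constant depends only on $T$, a bound for $w$, and the range of $\vp$.

(ii) There is a solution of class $C^{1,\alpha}$ for $0\le t\le c/\norm{w(0)}_{L^\infty}$, with $\norm{w}_{L^\infty}\le2\norm{w(0)}_{L^\infty}$. Here $c>0$ and a compact interval in $(0,\pi)$ containing the range of $\vp$ depend only on the distance from $\vp(0)$ to $\{0,\pi\}$. If $w(0)\in\bigcap_kH^k$, the solution is smooth.

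Both statements remain true with $t$ and $x$ interchanged.
\end{lemma}

\begin{proof}
(i) The speeds are Lipschitz continuous, say with constant $\Lambda$. Hence \eqref{diag} can be integrated along characteristics, and Gronwall's inequality gives $\norm{w}_{L^\infty}\le C\norm{w(0)}_{L^\infty}$. For $h>0$ let $\omega(t)$ be the essential supremum of $|w(t,x)-w(t,y)|$ over $|x-y|\le he^{-\Lambda t}$. Comparing two characteristics of the same family, we find
\[
\omega(t)\le C\omega(0)+C\int_0^t\big(\omega(r)+h\norm{w}_{L^\infty}\big)dr.
\]
This gives the estimate in $x$. The estimate in $t$ follows by moving along a characteristic.

(ii) For smooth data, the local theory of symmetrizable hyperbolic systems \cite[Ch.~2]{M} provides a smooth solution. It persists as long as $w$ stays bounded in $W^{1,\infty}$ and $\vp$ stays in a compact subset of $(0,\pi)$. On the stated interval these bounds follow from \eqref{diag}, from $\vp_t=w_1+w_2$, and from (i) with $\alpha=1$. General data are handled by mollification, (i), and the Arzel\`a--Ascoli theorem.

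Since $\lambda_i\ne0$, we may divide \eqref{diag} by $\lambda_i$ and repeat both arguments with $x$ as the evolution variable.
\end{proof}

For smooth solutions we also use the classical uniqueness in domains of determinacy and the continuous dependence on smooth data.

\section{Uniqueness of weak conservative solutions via a negative norm}

In this section we prove Theorem~\ref{thm:unique}. We first show that admissible solutions inherit the regularity of their data for a short time. We then compare two solutions of class $C^{1,1/3}$. Constants may depend on the range of $\vp$.

\subsection{The boundedness of $w$}

\begin{lemma}\label{lem:bounded}
If an admissible weak solution has $w(0)\in L^\infty$, then $w$ is bounded on $[0,t_0]\times\Real$ for some $t_0>0$.
\end{lemma}

\begin{proof}
Let $M(t)$ solve $M'=C_*M^2$ with $M(0)>\max_i\norm{w_i(0)}_{L^\infty}$, where $C_*$ is chosen below. Let $t_0$ be smaller than its blow-up time. Put $\zeta_i=\sgn(w_i)(|w_i|-M)_+$ and apply \eqref{renorm} to $\beta(t,w_i)=w_i^2-\zeta_i^2$. Then
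\[
\beta_w=2(w_i-\zeta_i),\qquad\beta_t=2M'|\zeta_i|,\qquad 0\le\beta\le\min(w_i^2,2M|w_i|).
\]
All terms are bounded by a multiple of $|w|^2$, so we may integrate over $\Real$. Using $\zeta(0)=0$, $E(t)\le E(0)$, and $\sum_iC_i(w)=0$, we get
\[
\int|\zeta(t)|^2dx\le\int_0^t\!\!\int\sum_i\Big(2\zeta_iQ_i(w)+\Lambda_i(w)\zeta_i^2-2M'|\zeta_i|\Big)dx\,dr.
\]
Subtract $\sum_iC_i(\zeta)=0$ from the integrand. Since $|w_i-\zeta_i|\le M$,
\[
\sum_i\Big(2\zeta_i\big(Q_i(w)-Q_i(\zeta)\big)+\Lambda_i(w-\zeta)\zeta_i^2\Big)\le CM^2\sum_i|\zeta_i|+CM|\zeta|^2.
\]
With $C_*=C$, Gronwall's inequality yields $\zeta=0$.
\end{proof}

\subsection{A norm for the difference of two solutions}

Let $L\ge1$ be an integer. Until the end of this section, constants are independent of $L$. For functions on $(-\infty,1)\times\Real$ that vanish for $t<0$, put
\[
|F|_0=\esssup_te^{-Lt}\norm{F(t)}_{L^\infty},\qquad |F|_{1/3}=\esssup_te^{-Lt}\norm{F(t)}_{C^{1/3}}.
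\]
For a distribution $S$ let
\[
[S]=\inf\big\{L|A|_{1/3}+|B|_{1/3}+|Z|_0\ \big|\ S=A_t+B_x+Z\big\},
\]
where $A$, $B$, and $Z$ vanish for $t<0$.

A \emph{speed} is a bounded Lipschitz function $\lambda(t,x)$. We write $D_\lambda F=F_t+(\lambda F)_x-\lambda_xF$. The product rule shows that, for bounded $F$ and bounded Lipschitz $c$,
\begin{equation}\label{rules}
[cF]\lesssim[F],\qquad [D_\lambda F]\lesssim L|F|_{1/3}.
\end{equation}

\begin{lemma}\label{lem:transport}
Let $f$ be bounded, vanish for $t<0$, and satisfy $f_t+(\lambda f)_x=S$ with $[S]<\infty$. Then $f=P_x+R$, where $P$ is Lipschitz continuous and
\[
L|P|_{1/3}+|D_\lambda P|_{1/3}+L|R|_0\lesssim[S].
\]
In particular, $[f]\lesssim[S]/L$.
\end{lemma}

\begin{proof}
Choose $A,B,Z$ realizing $[S]$ up to a factor two. Let $R_1$ solve $R_{1,t}+(\lambda R_1)_x=Z$ and vanish for $t<0$. Integration along characteristics gives $|R_1|_0\lesssim|Z|_0/L$. With $R=A+R_1$ we have
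\[
(f-R)_t+\big(\lambda(f-R)+\lambda A-B\big)_x=0.
\]
Hence there is a Lipschitz function $P$, vanishing for $t\le0$, with $P_x=f-R$ and $D_\lambda P=B-\lambda A$. Since the flow of $\lambda$ is bi-Lipschitz, another integration along characteristics gives $|P|_{1/3}\lesssim|B-\lambda A|_{1/3}/L$.
\end{proof}

We call $g$ a \emph{$\lambda$-wave} if $g$ and $D_\lambda g$ belong to $L^\infty(0,1;C^{1/3})$, and we denote the sum of the two norms by $\norm{g}_\lambda$. The exponent $\frac13$ enters through the next lemma, which is proved in the appendix.

\begin{lemma}\label{lem:product}
Let $f$ be as in Lemma~\ref{lem:transport}. Let $g$ be a $\sigma_1$-wave and $h$ a $\sigma_2$-wave, where $|\sigma_1-\lambda|$ and $|\sigma_2-\lambda|$ are bounded away from zero. Then
\[
[fgh]\lesssim\norm{g}_{\sigma_1}\norm{h}_{\sigma_2}\big([S]+2^{-2L/3}|f|_0\big).
\]
The constant depends only on these lower bounds and on the $W^{1,\infty}$ norms of the speeds. The choice $h=1$ is allowed.
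\end{lemma}

\subsection{The estimate satisfied by the difference}\label{sec:diff}

Let $(\vp,\psi)$ and $(\tilde\vp,\tilde\psi)$ be solutions of class $C^{1,1/3}$ with the same data. We show that they agree for a short time. The system is invariant under $(t,x)\mapsto(rt,rx)$. We may therefore assume that $w$ and $\tilde w$ have norm at most $\eta$ in $C^{1/3}([0,1]\times\Real)$, with $\eta$ as small as we like. Then $|\vp-\tilde\vp|\lesssim\eta$, so $\lambda_i$ is uniformly separated from $\lambda_j$ and $\tilde\lambda_j$ for $j\neq i$. By \eqref{diag}, $w_j$ and $w_j^2$ are $\lambda_j$-waves of norm $O(\eta)$. The same holds with tildes.

Write $\delta F=F-\tilde F$, extended by zero to $t<0$, and extend the speeds independently of $t$. For $p=1,2$ let
\[
f_{i,p}=\delta(w_i^p),\qquad S_{i,p}=(f_{i,p})_t+(\lambda_if_{i,p})_x.
\]
Then
\begin{equation}\label{sources}
S_{i,1}=\delta(Q_i+\Lambda_iw_i)-(\tilde w_i\,\delta\lambda_i)_x,\qquad S_{i,2}=\delta C_i-(\tilde w_i^2\,\delta\lambda_i)_x.
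\end{equation}
In particular, $d=\sum_{i,p}[S_{i,p}]$ is finite.

We start with $\delta\vp$. Write $f_{i,1}=P_{i,x}+R_i$ as in Lemma~\ref{lem:transport}. From $\delta\vp_t=f_{1,1}+f_{2,1}$ we see that the averages of $\delta\vp(t)$ over unit intervals are $O(e^{Lt}d/L)$. From $\vp_x=(w_2-w_1)/a$ we get
\[
\delta\vp_x=\Big(\frac{P_2-P_1}{a}\Big)_x+Z,\qquad |Z|_0\lesssim\frac dL+\eta|\delta\vp|_0.
\]
For small $\eta$ these two facts imply
\begin{equation}\label{deltaphi}
|\delta\vp|_{1/3}\lesssim d/L.
\end{equation}

By \eqref{deltaphi}, the terms in \eqref{sources} that contain $\delta\lambda_i$, or the difference of a coefficient, have norm $O(d/L)$. By \eqref{rules} and \eqref{cubic}, it remains to estimate
\begin{align*}
\delta(w_j^2)&=f_{j,2},\\
\delta(w_j^pw_k)&=f_{j,p}\,w_k+\tilde w_j^p\,f_{k,1},\qquad p=1,2,\\
\delta(w_jw_kw_l)&=f_{j,1}\,w_kw_l+\tilde w_j\,f_{k,1}\,w_l+\tilde w_j\tilde w_k\,f_{l,1},
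\end{align*}
where $j,k,l$ are distinct. Lemma~\ref{lem:transport} applies to the first line and Lemma~\ref{lem:product} to the other two. Thus
\[
d\lesssim(\eta+L^{-1})\,d+2^{-2L/3}.
\]
Fix $\eta$ small. Then $d\lesssim2^{-2L/3}$ for all large $L$, and hence $[f_{i,1}]\lesssim2^{-2L/3}$. For a test function $\phi$ supported in $t<\frac13$ this gives
\[
\Big|\iint f_{i,1}\,\phi\,dx\,dt\Big|\le C_\phi\,e^{L/3}\,2^{-2L/3}.
\]
The right-hand side tends to zero as $L\to\infty$, because $e<4$. Thus $w=\tilde w$ for $t\le\frac13$, and the two solutions agree there. We can now state the first main result.

\begin{theorem}\label{thm:unique}
For any data in $\D$ of class $C^{1,1/3}$ there are $T^*\in(0,\infty]$ and a conservative solution on $[0,T^*)$ which is of class $C^{1,1/3}$ on compact time intervals. If $T^*<\infty$, then $\norm{w(t)}_{L^\infty}+\norm{1/\sin\vp(t)}_{L^\infty}$ is unbounded as $t\uparrow T^*$. Every admissible weak solution on $[0,T]$ with the same data, and in particular every conservative one, coincides with this solution for $t<\min(T,T^*)$.
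\end{theorem}

\begin{proof}
Existence and the continuation criterion follow from Lemmas~\ref{lem:renorm} and~\ref{lem:classical}. Suppose an admissible solution agrees with this solution on a maximal interval $[0,t_1]$ with $t_1<\min(T,T^*)$. By weak continuity the two have the same data at $t_1$. Since $E(t_1)=E(0)$, the admissible solution remains admissible when restarted at $t_1$. By Lemmas~\ref{lem:bounded} and~\ref{lem:classical}(i), it is of class $C^{1,1/3}$ slightly beyond $t_1$. The estimate above then contradicts the maximality of $t_1$.
\end{proof}

\section{Introduction of an auxiliary family of smooth solutions}\label{sec:family}

We now construct smooth solutions with finitely many collisions. The counterexample will be obtained by letting the number of collisions tend to infinity.

Let $\bar\vp\in(0,\frac\pi4]$. A bar on a coefficient denotes its value at $\bar\vp$. Put
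\[
\bar\xi_j(t,x)=t-\frac{x}{\bar\lambda_j},\qquad \nu=\Big(1,\,0,\,-\frac{1+\bar\rho}2,\,-\frac{1-\bar\rho}2\Big).
\]
The numbers $\nu_1,\nu_3,\nu_4$ are nonzero, and they satisfy the resonance relations
\begin{equation}\label{resonance}
\sum_j\nu_j=0,\qquad\sum_j\nu_j\bar\xi_j=0.
\end{equation}
The vectors $\nabla\bar\xi_j$ are pairwise independent. Hence, up to a factor, \eqref{resonance} is the only linear relation between $\nabla\bar\xi_1,\nabla\bar\xi_3,\nabla\bar\xi_4$. By \eqref{cubic}, the coefficient of $w_1w_3w_4$ in $C_i$ equals $4\bar\Gamma\nu_i$ at $\bar\vp$.

The response of the relative phase will be described by the kernels
\begin{align*}
\LL(t,x)&=\sum_j\nu_j\bar\kappa_j\meas\{r>0\mid |x-\bar\lambda_jr|<\bar a(t-r)\},\\
\M(t,x)&=\sum_{i,j}\nu_i\nu_j\bar\kappa_i\bar\kappa_j\meas\{(r,r')\in\Real_+^2\mid |x-\bar\lambda_ir-\bar\lambda_jr'|<\bar a(t-r-r')\}.
\end{align*}
They are positively homogeneous of degrees one and two, and $|\LL|\lesssim t_+$, $|\M|\lesssim t_+^2$. They are continuous at $(1,0)$, since for $|x|<\bar at$ each set lies between the dilates by $t\pm|x|/\bar a$ of the corresponding set for $(1,0)$. The following lemma is proved in the appendix.

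\begin{lemma}\label{lem:coeff}
For all but finitely many $\bar\vp\in(0,\frac\pi4]$ one has $\bar\Gamma>0$, $\LL(1,0)\ne0$, and $\M(1,0)\neq0$, and there are real numbers $\beta_3,\beta_4$ with
\begin{equation}\label{balance}
4\bar\Gamma\beta_3\beta_4-\bar\kappa_3(\beta_3^2+\beta_4^2)=\tfrac12\bar\kappa_1+\bar\kappa_3.
\end{equation}
\end{lemma}

Fix such a $\bar\vp$ and a time $T>0$. Choose $V\geq2$ with $V^{-1}<a,b<V$ for all $\vp$, and let $\theta=1/(8V^2)$.

\subsection{The wave packets}

Take $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. Take a nonzero $\gamma\in C_c^\infty(-\theta,\theta)$ with $0\le\gamma\le\frac12$. Define $H_1(\sigma,y)=\chi(\sigma)\cos y$, $H_2=0$, and
\[
H_j(\sigma,y)=\chi(\sigma)\Big(\beta_j+\gamma(\sigma)\cos(\nu_jy)+\sqrt{1-\gamma^2(\sigma)}\,\cos(2\nu_jy)\Big),\qquad j=3,4.
\]
Only the middle term will be resonant. The last term makes the mean of $H_j^2$ over $y$ equal to the constant $\beta_j^2+\frac12$ for $|\sigma|\le\frac12$.

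Let
\begin{equation}\label{constants}
I=\frac{\bar b}8\Big(\int\gamma\Big)^2,\qquad
c_0=\frac{\pi\bar a}{4\bar\Gamma(1-\theta)^2|\M(1,0)|\,I},\qquad
c_1=\frac{2\bar a}{\LL(1,0)\int\chi}.
\end{equation}
The time, width, amplitude, and frequency of the $n$th collision are
\begin{equation}\label{scales}
\tau_n=\theta^n,\qquad \ell_n=\tau_n^2,\qquad \eps_n=\frac1{n!},\qquad N_n=\frac{c_0}{\eps_{n+1}^3\ell_{n+1}^2\tau_n^2}.
\end{equation}
They satisfy
\begin{equation}\label{scalerel}
N_n\eps_n^3\ell_n^2\tau_n^2=O(n^3),\quad N_n\eps_n^4\to0,\quad N_n\ell_n\eps_n\to\infty,\quad \frac{N_{n+1}\tau_{n+1}}{N_n\tau_n}\to\infty.
\end{equation}
Moreover, $\sum_n\eps_nN_n^\alpha<\infty$ for every $\alpha<\frac13$.

Let $n_0$ be large and $m\ge n_0$. Put
\[
h_j(t)=\sum_{n=n_0}^m\eps_nH_j\Big(\frac{t-\tau_n}{\ell_n},N_n(t-\tau_n)\Big).
\]
For each $\alpha<\frac13$, the norm $\norm{h_j}_{C^\alpha}$ is bounded uniformly in $m$, by a quantity that tends to zero as $n_0\to\infty$.

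\subsection{The solutions}

The \emph{reference solution} $(\vp,\psi)$ is the solution of \eqref{sys} with the data
\[
w_j(t,0)=h_j(t),\qquad \vp(0,0)=\bar\vp,\qquad\psi(0,0)=0
\]
on the line $x=0$. By Lemma~\ref{lem:classical}, it exists and is smooth for $|x|\le2$ if $n_0$ is large.

For $s\in[0,\pi]$ let $(\vp^s,\psi^s)$ be the solution whose data at $t=0$ are
\begin{equation}\label{data}
(\vp^s-\bar\vp,\psi^s,\vp_t^s,\psi_t^s)=\chi(x/2)\,(\vp-\bar\vp,\psi,\vp_t,\psi_t)+(0,0,s\,e_m,0),
\end{equation}
where
\[
e_m(x)=\frac{c_1}{N_m\tau_m\ell_m}\,\chi\Big(\frac x{\ell_m}\Big),\qquad\text{so that }\norm{e_m}_{W^{1,\infty}}\lesssim\eps_m^3.
\]
For large $n_0$, Lemma~\ref{lem:classical} shows that these solutions are smooth on $[0,T]\times\Real$ and that
\begin{equation}\label{uniform}
\sup_{m,s}\norm{w^s}_{C^\alpha([0,T]\times\Real)}<\infty\qquad\text{for every }\alpha<\tfrac13.
\end{equation}
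They equal $(\bar\vp,0)$ for $|x|\ge2+VT$.

For $X=(t,x)$ write $|X|=|t|+V|x|$. With $X_n=(\tau_n,0)$, introduce
\begin{gather*}
\Omega_n=\{|X|\le2V^2\tau_n\},\qquad \lozenge_n=\{|X-X_n|\le\ell_n/2\},\\
\Delta_n=\{t\ge0,\ Vt+|x|\le2V\tau_n\}.
\end{gather*}
Then $\lozenge_n\subset\Delta_n\subset\Omega_n$. A characteristic followed towards the line $x=0$ does not leave $\Omega_n$ or $\lozenge_n$. One followed backward to $t=0$ does not leave $\Delta_n$. Only the terms of $h_j$ with index at least $n$ meet $\Omega_n$. For large $n_0$, the solution with $s=0$ equals the reference solution in $\Delta_{n_0}$.

\subsection{The relative phases}

For the reference solution, let $\xi_j(X)$ be the time at which the $j$-characteristic through $X$ meets $x=0$. In $\Delta_{n_0}$ define $\xi_j^s$ by
\[
\xi^s_{j,t}+\lambda_j(\vp^s)\,\xi^s_{j,x}=0,\qquad\xi_j^s(0,x)=\xi_j(0,x).
\]
Finally, put
\begin{equation}\label{phase}
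\Theta^s=\sum_j\nu_j\xi_j^s,\qquad \vt_n(s)=N_n\Theta^s(X_n).
\end{equation}
By \eqref{resonance}, $\vt_n(0)=0$. We omit the superscript when $s=0$.

\section{Non-uniqueness below the exponent $1/3$}

In this section we make \eqref{rec:intro} precise and then let $m\to\infty$. Fix $n$ with $n_0\le n\le m$, and write $\eps,\ell,\tau,N$ for $\eps_n,\ell_n,\tau_n,N_n$. All constants are independent of $n_0$, $n$, $m$, and $s$. The symbol $o(1)$ denotes a quantity that tends to zero as $n\to\infty$, uniformly in the other parameters. We increase $n_0$ when necessary. From now on $\delta F=F^s-F$.

Gronwall's inequality, applied to \eqref{diag} first in $\Omega_n$ and then in $\Delta_n$, gives $w=O(\eps)$ and $w^s=O(\eps)$ in these respective sets. We also have $(\partial_t+\lambda_j\partial_x)\xi_{j,x}=-\lambda_{j,x}\xi_{j,x}$. Integrating along characteristics, we obtain
\begin{equation}\label{crude}
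\begin{aligned}
\vp^s&=\bar\vp+O(\eps\tau),& w_j^s&=h_j(\xi_j^s)+O(\eps^2\tau),\\
\xi_j^s&=\bar\xi_j+O(\eps\tau^2),\qquad&\nabla\xi_j^s&=\nabla\bar\xi_j+O(\eps\tau).
\end{aligned}
\end{equation}
These estimates hold in $\Delta_n$, and for the reference solution in all of $\Omega_n$.

The leading term $W_j=h_j(\xi_j^s)$ is a sum of \emph{modes}
\begin{equation}\label{mode}
\eps_pH_{j,k}\Big(\frac{\xi_j^s-\tau_p}{\ell_p}\Big)e^{\ii k\nu_jN_p(\xi_j^s-\tau_p)},
\end{equation}
where the $H_{j,k}$ are the Fourier coefficients of $H_j$. Here $n\le p\le m$ is the \emph{level} of the mode, $k=\pm1$ for $j=1$, and $|k|\le2$ for $j=3,4$. The \emph{wave vector} of the mode is $k\nu_jN_p\nabla\bar\xi_j$.

Oscillating products will be removed as follows. Suppose $\nabla\Psi=\omega+O(\eps\tau\Vert\omega\Vert)$ for a constant vector $\omega$ of Euclidean length $\Vert\omega\Vert\gtrsim N$. Then for any smooth amplitude $c$,
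\begin{equation}\label{nonstat}
c\,e^{\ii\Psi}=\operatorname{div}_{t,x}\Big(\frac{\omega\,c\,e^{\ii\Psi}}{\ii\Vert\omega\Vert^2}\Big)+O\Big(\eps\tau|c|+\frac{\Vert\nabla c\Vert}N\Big).
\end{equation}

We also need a form of d'Alembert's formula. Equation \eqref{sys1} can be written as
\begin{equation}\label{meanfield}
(a^{-1/2}\vp_t)_t-(a^{3/2}\vp_x)_x=a^{-1/2}\Phi,\qquad \Phi=4\Gamma w_3w_4-\sum_i\kappa_iw_i^2.
\end{equation}
Let $v=\int_{\bar\vp}^\vp a^{1/2}$. The form $\varpi=a^{-1/2}\vp_t\,dx+a^{3/2}\vp_x\,dt$ equals $dv$ on $1$-characteristics and $-dv$ on $2$-characteristics. By \eqref{meanfield}, $d\varpi=a^{-1/2}\Phi\,dt\wedge dx$.

\subsection{The relative phase of the reference solution}

\begin{lemma}\label{lem:flat}
The reference solution satisfies $\vp=\bar\vp+O(\eps^2)$ in $\Omega_n$, and $N\Theta=o(1)$ in $\lozenge_n$.
\end{lemma}

\begin{proof}
Let $G$ be the region bounded by the line $x=0$ and the $1$- and $2$-characteristics through $X\in\Omega_n$. On $x=0$ we have $w_2=0$, and hence $\varpi=-dv$ there. Stokes' theorem for $\varpi+dv$ yields
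\begin{equation}\label{side}
2\big|v(X)-v(\xi_1(X),0)\big|=\Big|\iint_Ga^{-1/2}\Phi\Big|.
\end{equation}
Since $\vp_t(t,0)=h_1(t)$, integration by parts gives $v(\xi_1(X),0)=O(\eps/N)$. As $\Phi=O(\eps^2)$, the first claim follows.

Now let $X\in\lozenge_n$, so that $G\subset\lozenge_n$. By \eqref{crude}, the integrand in \eqref{side} equals $\bar a^{-1/2}\Phi(\bar\vp;W)+O(\eps^3\tau)$. In $\lozenge_n$ we have $|\xi_j-\tau|\le\ell/2$. Thus only the level $n$ occurs, and the factors $\chi$ equal one. The non-oscillating terms of $\Phi(\bar\vp;W)$ add up to
\[
\eps^2\Big(4\bar\Gamma\beta_3\beta_4-\tfrac12\bar\kappa_1-\bar\kappa_3(\beta_3^2+\beta_4^2+1)\Big),
\]
which vanishes by \eqref{balance}. By \eqref{nonstat}, every other term has integral $O(\eps^3\tau\ell^2+\eps^2\ell/N)$ over $G$. Hence $\vp=\bar\vp+O(\eps^3\tau\ell^2)$ in $\lozenge_n$.

Along a $j$-characteristic, $d\bar\xi_j/dx=1/\lambda_j-1/\bar\lambda_j$. Therefore $\xi_j=\bar\xi_j+O(\eps^3\tau\ell^3)$ in $\lozenge_n$. By \eqref{resonance} and \eqref{scalerel}, $N\Theta=O(n^3\ell/\tau)=o(1)$.
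\end{proof}

\subsection{The energy exchanged in the collisions}

A function on $\Delta_n$ is called \emph{negligible} if it equals $A_t+B_x+Z$ with smooth $A,B,Z=O(\eps^4)$. In $\Delta_n$ define
\[
\T_p^s=\frac14\eps_p^3\,\gamma\Big(\frac{\xi_3^s-\tau_p}{\ell_p}\Big)\gamma\Big(\frac{\xi_4^s-\tau_p}{\ell_p}\Big)\cos(N_p\Theta^s),\qquad \T^s=\sum_{p=n}^m\T_p^s.
\]

\begin{lemma}\label{lem:exchange}
The function $\T_p^s$ is supported in $\lozenge_p$, and $C_i(\vp^s;w^s)-4\bar\Gamma\nu_i\T^s$ is negligible.
\end{lemma}

\begin{proof}
We have $\max_{j=3,4}|\bar\xi_j(X)|\ge V^{-2}|X|$. Since $\Delta_n$ is convex, \eqref{crude} implies
\[
|X-X_p|\le(V^2+o(1))\max_{j=3,4}|\xi_j^s(X)-\xi_j^s(X_p)|.
\]
By \eqref{crude} with $p$ in place of $n$, $\xi_j^s(X_p)=\tau_p+O(\eps_p\ell_p)$. Thus $|X-X_p|\le\ell_p/4$ wherever both factors $\gamma$ are nonzero. At such points we also have $\chi((\xi_1^s-\tau_p)/\ell_p)=1$.

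By \eqref{crude}, $C_i(\vp^s;w^s)=C_i(\bar\vp;W)+O(\eps^4)$. Since $W_2=0$, each monomial in \eqref{cubic} consists of $W_1$ and two factors from the families $3$ and $4$. Consider a product of three modes. Let $p$ be the highest level among the factors with $k\ne0$, and add the wave vectors of the factors of level $p$. There are three cases.
\begin{enumerate}
\item The sum is nonzero. It is $N_p$ times a vector from a fixed finite set, so it dominates the wave vectors of lower levels. Hence \eqref{nonstat} applies.
\item The sum is zero, and exactly two factors of level $p$ have $k\ne0$. These belong to the same twist family, and their phases cancel identically. Only the phase of the mode of $W_1$ remains, so \eqref{nonstat} applies again.
\item The sum is zero, and all three factors have level $p$ and $k\ne0$. Then they belong to the families $1,3,4$, and by \eqref{resonance} they share the value $k=\pm1$. These two products add up to $\T_p^s$.
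\end{enumerate}
Summed over all products, the amplitudes are $O(\eps^3)$ and their gradients are $O(\eps^3/\ell)$. Since $1/(N\ell)\lesssim\eps$, the first two cases contribute a negligible function.
\end{proof}

\subsection{The displacement of the characteristics}

\begin{lemma}\label{lem:response}
For $X=(t,x)\in\Delta_n$,
\begin{equation}\label{response}
\delta\Theta(X)=\frac s{2\bar a}\int\LL(t,x-y)e_m(y)\,dy-\frac{2\bar\Gamma}{\bar a}\iint_{\Delta_n}\M(X-Y)\,\delta\T(Y)\,dY+O(\eps^4).
\end{equation}
\end{lemma}

\begin{proof}
Let $\bar G(X)=\{(r,y)\mid r>0,\ |x-y|<\bar a(t-r)\}$, and put
\[
\K F(X)=\iint_{\bar G(X)}F,\qquad\I_jF(t,x)=\int_0^tF(t-r,x-\bar\lambda_jr)\,dr.
\]
If $F$ is negligible, then $\K F=O(\eps^4)$ by the divergence theorem. Moreover, $\I_jF$ is negligible, because $A_t=(\partial_t+\bar\lambda_j\partial_x)A-\bar\lambda_jA_x$ and $\I_j$ commutes with $\partial_x$.

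\emph{Step 1: d'Alembert's formula.} Let $x_1\le x_2$ be the feet at $t=0$ of the $1$- and $2$-characteristics through $X$, and let $G$ be the region between these curves. Stokes' theorem gives
\[
2v(X)=v(0,x_1)+v(0,x_2)+\int_{x_1}^{x_2}(a^{-1/2}\vp_t)(0,y)\,dy+\iint_Ga^{-1/2}\Phi,
\]
and likewise for $\vp^s$. Let $d=\norm{\delta\vp}_{L^\infty(\Delta_n)}$. The feet for the two solutions differ by $O(d)$, while $v_x$ and $\vp_t$ are $O(\eps)$. Hence
\[
2\,\delta v(X)=s\int_{x_1^s}^{x_2^s}a^{-1/2}e_m\,dy+\delta\iint_Ga^{-1/2}\Phi+O(\eps d).
\]
It follows that $d=O(\eps^2)$. By Lemma~\ref{lem:flat},
\begin{equation}\label{second}
\vp^s=\bar\vp+O(\eps^2)\quad\text{in }\Delta_n.
\end{equation}
All characteristics in $\Delta_n$ are therefore within $O(\eps^2)$ of straight lines with speeds $\bar\lambda_j$. Replacing $G$ and $G^s$ by $\bar G(X)$ and freezing the coefficients thus costs $O(\eps^4)$. We arrive at
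\begin{equation}\label{dalembert}
2\bar a\,\delta\vp=s\int_{x-\bar at}^{x+\bar at}e_m\,dy+\K\Big(4\bar\Gamma\,\delta(w_3w_4)-\sum_i\bar\kappa_i\,\delta(w_i^2)\Big)+O(\eps^4+\eps d).
\end{equation}

\emph{Step 2: the term $\delta(w_3w_4)$.} By \eqref{sys2}, each solution has a potential $\psi^*$ with
\[
\psi^*_x=q^2\psi_t,\qquad\psi^*_t=q^2b^2\psi_x,\qquad\psi^*(0,0)=0.
\]
Both $\delta\psi$ and $\delta\psi^*$ vanish on the base of $\Delta_n$. By \eqref{second},
\[
(\partial_t\pm\bar b\,\partial_x)(\delta\psi^*\mp\bar q^2\bar b\,\delta\psi)=O(\eps^3).
\]
Thus $\delta\psi$ and $\delta\psi^*$ are $O(\eps^3)$. Since $4w_3w_4=\psi_t\psi^*_x-\psi_x\psi^*_t$, we have
\[
4\,\delta(w_3w_4)=\big(\psi^{*s}_x\,\delta\psi-\psi_x\,\delta\psi^*\big)_t-\big(\psi^{*s}_t\,\delta\psi-\psi_t\,\delta\psi^*\big)_x,
\]
which is negligible.

\emph{Step 3: the energy densities.} By \eqref{second}, $(\lambda_i-\bar\lambda_i)w_i^2=O(\eps^4)$ for both solutions. Hence \eqref{energy} and Lemma~\ref{lem:exchange} show that
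\[
(\partial_t+\bar\lambda_i\partial_x)\,\delta(w_i^2)-4\bar\Gamma\nu_i\,\delta\T
\]
is negligible. At $t=0$ we have $\delta(w_i^2)=O(\eps^4)$. Therefore $\delta(w_i^2)-4\bar\Gamma\nu_i\I_i\delta\T$ is negligible. Now \eqref{dalembert} reads $2\bar a\,\delta\vp=\RR+O(\eps^4+\eps d)$, where
\[
\RR=s\int_{x-\bar at}^{x+\bar at}e_m\,dy-4\bar\Gamma\sum_i\nu_i\bar\kappa_i\,\K\I_i\,\delta\T.
\]
Both $\RR$ and its Lipschitz constant are $O(\eps^3)$. Hence $d=O(\eps^3)$, and
\[
2\bar a\,\delta\vp=\RR+O(\eps^4).
\]

\emph{Step 4: the characteristics.} By \eqref{crude} and Step 3,
\[
\big(\partial_t+\lambda_j(\vp^s)\partial_x\big)\delta\xi_j=-\xi_{j,x}\,\delta\lambda_j=\frac{\bar\kappa_j}{2\bar a}\RR+O(\eps^4),
\]
and $\delta\xi_j=0$ at $t=0$. Integrate along the characteristic. By the Lipschitz bound for $\RR$, we may replace it by the straight line. This gives $\delta\xi_j=\frac{\bar\kappa_j}{2\bar a}\I_j\RR+O(\eps^4)$. Multiply by $\nu_j$, sum over $j$, and apply Fubini's theorem to obtain \eqref{response}.
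\end{proof}

\subsection{The recursion satisfied by the relative phases}

\begin{lemma}\label{lem:rec}
If $n=m$, then $\vt_n(s)=s+o(1)$. If $n<m$, then
\[
|\vt_n(s)|=\frac\pi2\big(1-\cos\vt_{n+1}(s)\big)+o(1).
\]
\end{lemma}

\begin{proof}
Let $X\in\lozenge_n$ and multiply \eqref{response} by $N$. By Lemma~\ref{lem:flat}, the left-hand side becomes $N\Theta^s(X)+o(1)$. The error $O(N\eps^4)$ is $o(1)$.

If $n=m$, the first term on the right is $s+o(1)$, by the choice of $c_1$ and the continuity of $\LL$ at $(1,0)$. If $n<m$, it is $O(N_n\tau_n/(N_m\tau_m))=o(1)$.

For the second term we use that $\delta\T_p$ is supported in $\lozenge_p$ and has $L^1$ norm $O(\eps_p^3\ell_p^2)$.
\begin{itemize}
\item For $p=n$ the kernel is $O(\ell^2)$. The contribution is $O(N\eps^3\ell^4)=O(n^3\tau^2)=o(1)$.
\item The levels $p\ge n+2$ contribute $O(N\tau^2\eps_{n+2}^3\ell_{n+2}^2)=o(1)$.
\item For $p=n+1$ we have $\M(X-Y)=\tau^2\big((1-\theta)^2\M(1,0)+o(1)\big)$.
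\end{itemize}
Thus $N\Theta^s(X)=s+o(1)$ if $n=m$. If $n<m$, then by \eqref{scales},
\begin{equation}\label{prerec}
N\Theta^s(X)=-\frac{2\bar\Gamma}{\bar a}(1-\theta)^2\M(1,0)\,\frac{c_0}{\eps_{n+1}^3\ell_{n+1}^2}\iint\delta\T_{n+1}+o(1).
\end{equation}

In both cases the main term is independent of $X$. Hence $N_n\Theta^s=\vt_n(s)+o(1)$ throughout $\lozenge_n$, for every $n\le m$. Apply this with $n+1$ in place of $n$, and use $(\xi_3^s,\xi_4^s)$ as variables of integration. Their Jacobian is $2/\bar b+o(1)$, so
\[
\iint\T^s_{n+1}=\eps_{n+1}^3\ell_{n+1}^2\big(I\cos\vt_{n+1}(s)+o(1)\big).
\]
Insert this in \eqref{prerec}, and use $\vt_{n+1}(0)=0$ and the definition of $c_0$.
\end{proof}

\subsection{Summary}

Fix $n_0$ so large that the errors in Lemma~\ref{lem:rec} are at most $\frac14$. If $\big||\vt|-\pi\big|\le\frac12$, then $\frac\pi2(1-\cos\vt)$ is within $\frac\pi{16}<\frac14$ of $\pi$. Downward induction from $n=m$ therefore gives
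\begin{equation}\label{separated}
\vt_n(0)=0,\qquad|\vt_n(\pi)|\ge\pi-\tfrac12>2\qquad\text{for }n_0\le n\le m.
\end{equation}
The function $s\mapsto\vt_{n_0}(s)$ is continuous. Thus for each $\vt\in[0,2]$ and each $m$ there is an $s_m\in[0,\pi]$ with $|\vt_{n_0}(s_m)|=\vt$.

Now let $m\to\infty$. Pass to a subsequence along which the data \eqref{data} with $s=0$ converge in $C^{1,\alpha}\times C^\alpha$ for all $\alpha<\frac13$. We may also assume that the functions $\xi_j(0,\cdot)$ converge uniformly on the base of $\Delta_{n_0}$, with limits $\xi_j^\infty$. This subsequence does not depend on $\vt$. Since $e_m\to0$ in $W^{1,\infty}$, the data have the same limit for every choice of $s_m$.

Given $\vt$, the bound \eqref{uniform} provides a further subsequence along which $(\vp^{s_m},\psi^{s_m})$ converges in $C^{1,\alpha}([0,T]\times\Real)$ for all $\alpha<\frac13$. The limit is a weak solution with the limiting data, and it is conservative by Lemma~\ref{lem:renorm}. Its speeds are Lipschitz continuous, so the characteristics converge as well. If $y_j$ is the foot of its $j$-characteristic through $X_{n_0}$, then
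\[
N_{n_0}\Big|\sum_j\nu_j\,\xi_j^\infty(y_j)\Big|=\vt.
\]
The left-hand side is determined by the limiting solution. Hence different values of $\vt$ give different solutions.

The same argument applies to the choices $s_m=0$ and $s_m=\pi$. By \eqref{separated}, the two resulting solutions differ in every $\Delta_n$. Finally, the data are as small as we like when $n_0$ is large. This establishes the second main result.

\begin{theorem}\label{thm:non}
Let $K_1,K_2,K_3>0$ with $K_1\ne K_2$. For all but finitely many $\bar\vp\in(0,\frac\pi4]$, and for all $T,\eta>0$, there are initial data in $\D$ with the following properties.
\begin{enumerate}
\item The data equal $(\bar\vp,0,0,0)$ for $|x|\ge2$, satisfy $\norm{w(0)}_{L^\infty}\le\eta$, and are of class $C^{1,\alpha}$ for every $\alpha<\frac13$.
\item There is a continuum of conservative solutions of \eqref{sys} on $[0,T]$ with these data. All of them are of class $C^{1,\alpha}$ for every $\alpha<\frac13$, and they satisfy $d\mu_i(t)=w_i^2(t)\,dx$ for all $t$. Two of them differ in every neighborhood of the origin.
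\item Each of these solutions is the limit of a sequence of smooth solutions of \eqref{sys}, in $C^{1,\alpha}([0,T]\times\Real)$ for every $\alpha<\frac13$.
\end{enumerate}
\end{theorem}

\begin{remark}
Up to the constant state, the data belong to $H^r\times H^{r-1}$ for all $r<\frac43$. By (3), the solution map for smooth data has no continuous extension from these spaces, or from the energy space, into distributions. For $K_1\ne K_2$, statements on continuous dependence, cf.~\cite{ZZ12}, must therefore exclude these data or use a stronger topology. Likewise, the smooth flow cannot be uniformly Lipschitz continuous near $(\bar\vp,0)$ in any metric that is dominated by the $C^1$ distance on perturbations with a fixed compact support and that controls convergence in distributions.
\end{remark}

\appendix

\section{Proof of Lemma~\ref{lem:product} and Lemma~\ref{lem:coeff}}

\begin{proof}[Proof of Lemma~\ref{lem:product}]
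We may assume $\norm{g}_{\sigma_1}=\norm{h}_{\sigma_2}=1$. Write $f=P_x+R$ as in Lemma~\ref{lem:transport}. Since $[Rgh]\le|R|_0\lesssim[S]$, it suffices to estimate $P_xgh$.

For $k\ge0$ let $J_k$ be convolution in $x$ with a standard mollifier $\phi_k$ of width $2^{-k}$, and let $J_{-1}=0$. Put
\[
F_k=(J_k-J_{k-1})F,\qquad F^{(k)}=F-J_{k-1}F.
\]
Then $F^{(0)}=F$ and $F^{(k)}=F_k+F^{(k+1)}$. For a speed $\sigma$, the commutator $(D_\sigma J_k-J_kD_\sigma)F$ equals
\[
\int\Big(\phi_k'(x-y)\big(\sigma(x)-\sigma(y)\big)+\phi_k(x-y)\sigma_x(y)\Big)\big(F(y)-F(x)\big)dy,
\]
which is $O(2^{-k/3}\norm{F}_{C^{1/3}})$. At almost every time we therefore have
\begin{equation}\label{LP}
\begin{aligned}
\Vert F_k\Vert_{L^\infty}+\Vert F^{(k)}\Vert_{L^\infty}+2^{-k}\Vert \partial_xF_k\Vert_{L^\infty}&\lesssim2^{-k/3}\norm{F}_{C^{1/3}},\\
\Vert F_k\Vert_{C^{1/3}}+\Vert F^{(k)}\Vert_{C^{1/3}}&\lesssim\norm{F}_{C^{1/3}},\\
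\Vert D_\sigma F_k\Vert_{L^\infty}+\Vert D_\sigma F^{(k)}\Vert_{L^\infty}&\lesssim2^{-k/3}\big(\norm{F}_{C^{1/3}}+\norm{D_\sigma F}_{C^{1/3}}\big).
\end{aligned}
\end{equation}

Grouping the terms by their lowest frequency gives
\begin{align*}
P_xgh&=\sum_{k=0}^{L-1}\Big(\partial_xP_k\,g^{(k)}h^{(k)}+P^{(k+1)}_x\,g_k\,h^{(k)}+P_x^{(k+1)}g^{(k+1)}h_k\Big)\\
&\quad+P_x^{(L)}g^{(L)}h^{(L)}.
\end{align*}
The last term satisfies
\[
|P_x^{(L)}g^{(L)}h^{(L)}|_0\lesssim2^{-2L/3}|f-R|_0\lesssim2^{-2L/3}|f|_0+[S].
\]
For the first term in the sum, \eqref{LP} gives
\[
|\partial_xP_k\,g^{(k)}h^{(k)}|_0\lesssim|P|_{1/3}\lesssim[S]/L.
\]

For the second term put $G=g_kh^{(k)}/(\sigma_2-\lambda)$. Since $D_{\sigma_2}-D_\lambda=(\sigma_2-\lambda)\partial_x$,
\[
P_x^{(k+1)}g_kh^{(k)}=D_{\sigma_2}\big(GP^{(k+1)}\big)-P^{(k+1)}D_{\sigma_2}G-G\,D_\lambda P^{(k+1)}.
\]
There is no contribution from $t=0$, because $P$ is Lipschitz continuous and vanishes there. From \eqref{LP} and $D_{\sigma_2}g_k=D_{\sigma_1}g_k+(\sigma_2-\sigma_1)\partial_xg_k$ we get
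\[
\norm{G}_{L^\infty}\lesssim2^{-2k/3},\qquad\norm{G(t)}_{C^{1/3}}\lesssim2^{-k/3},\qquad\norm{D_{\sigma_2}G}_{L^\infty}\lesssim2^{k/3}.
\]
Together with \eqref{rules} and Lemma~\ref{lem:transport}, this yields
\begin{align*}
[P_x^{(k+1)}g_kh^{(k)}]&\lesssim2^{-2k/3}L|P|_{1/3}+|P|_{1/3}+2^{-k}\big(|P|_{1/3}+|D_\lambda P|_{1/3}\big)\\
&\lesssim\big(2^{-2k/3}+L^{-1}\big)[S].
\end{align*}
The third term is treated in the same way, with the roles of $g$ and $h$ interchanged. The sum over $0\le k<L$ is thus $O([S])$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coeff}]
We omit the bars on the coefficients. With $y=\sin^2\bar\vp\le\frac12$ we have $(qb)^2=K_3y+(K_2-K_3)y^2$. Its derivative in $y$ is $K_3(1-2y)+2K_2y>0$. Thus $q'>0$ and $(qb)'>0$, and
\[
2\Gamma=\frac{q'}q+\frac{(qb)'}{qb}>0.
\]
The quadratic form on the left of \eqref{balance} equals $4q'/q>0$ at $(1,1)$ and $-4(qb)'/(qb)<0$ at $(1,-1)$. It therefore takes every real value.

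Let $p_j=|\lambda_j|/a$ and $z_j=\nu_j\kappa_j/(1+p_j)$. Then
\[
z_1=\frac{\kappa_1}2,\qquad z_2=0,\qquad z_3=-\frac{\kappa_3}2,\qquad z_4=-\frac{(1-\rho)\kappa_3}{2(1+\rho)}.
\]
The $j$th interval in $\LL(1,0)$ has length $1/(1+p_j)$, so
\[
\LL(1,0)=\sum_jz_j=\frac{\kappa_1}2-\frac{\kappa_3}{1+\rho}.
\]
Consider the set with indices $i,j$ in $\M(1,0)$. If $\lambda_i\lambda_j>0$, it is the triangle with vertices $(0,0)$, $(\frac1{1+p_i},0)$, and $(0,\frac1{1+p_j})$. If $\lambda_i\lambda_j<0$, it is a quadrilateral with the additional vertex $(p_j,p_i)/(p_i+p_j)$. The respective areas are
\[
\frac1{2(1+p_i)(1+p_j)}\qquad\text{and}\qquad\frac1{2(1+p_i)(1+p_j)}\Big(1+\frac{2p_ip_j}{p_i+p_j}\Big).
\]
Consequently,
\[
2\M(1,0)=\LL(1,0)^2-\frac{\rho(1-\rho)\kappa_3}{1+\rho}\Big(\frac{\kappa_1}{1+\rho}-\frac{\kappa_3}2\Big).
\]

Both expressions are real analytic functions of $\bar\vp\in\Real$. As $\bar\vp\to0$,
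\[
\rho=1+O(\bar\vp^2),\qquad\kappa_1=\frac{K_1-K_3}{K_3}\bar\vp+O(\bar\vp^3),\qquad\kappa_3=\frac{K_2-K_3}{K_3}\bar\vp+O(\bar\vp^3).
\]
Hence
\[
\LL(1,0)=\frac{K_1-K_2}{2K_3}\,\bar\vp+O(\bar\vp^3),\qquad\M(1,0)=\frac{(K_1-K_2)^2}{8K_3^2}\,\bar\vp^2+O(\bar\vp^4).
\]
Since $K_1\neq K_2$, neither function vanishes identically. Each therefore has only finitely many zeros in $[0,\frac\pi4]$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} G.~Al\`\i\ and J.~K. Hunter. Orientation waves in a director field with rotational inertia. {\it Kinet. Relat. Models} 2 (2009) 1--37.

\bibitem{BC} A.~Bressan and G.~Chen. Lipschitz metrics for a class of nonlinear wave equations. {\it Arch. Ration. Mech. Anal.} 226 (2017) 1303--1343.

\bibitem{BCZ} A.~Bressan, G.~Chen, and Q.~Zhang. Unique conservative solutions to a variational wave equation. {\it Arch. Ration. Mech. Anal.} 217 (2015) 1069--1101.

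\bibitem{BHR} A.~Bressan, H.~Holden, and X.~Raynaud. Lipschitz metric for the Hunter--Saxton equation. {\it J. Math. Pures Appl.} 94 (2010) 68--92.

\bibitem{BZ} A.~Bressan and Y.~Zheng. Conservative solutions to a nonlinear variational wave equation. {\it Comm. Math. Phys.} 266 (2006) 471--497.

\bibitem{CCD} H.~Cai, G.~Chen, and Y.~Du. Uniqueness and regularity of conservative solution to a wave system modeling nematic liquid crystal. {\it J. Math. Pures Appl.} 117 (2018) 185--220.

\bibitem{CCDS} H.~Cai, G.~Chen, Y.~Du, and Y.~Shen. Uniqueness of conservative solutions to a one-dimensional general quasilinear wave equation through variational principle. arXiv:2007.14582.

\bibitem{CCS} H.~Cai, G.~Chen, and Y.~Shen. Lipschitz optimal transport metric for a wave system modeling nematic liquid crystals. arXiv:2304.11535.

\bibitem{CZZ} G.~Chen, P.~Zhang, and Y.~Zheng. Energy conservative solutions to a nonlinear wave system of nematic liquid crystals. {\it Commun. Pure Appl. Anal.} 12 (2013) 1445--1468.

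\bibitem{CVY} R.~M. Chen, A.~F. Vasseur, and C.~Yu. Non-uniqueness for continuous solutions to 1D hyperbolic systems. Preprint, 2024.

\bibitem{CP} M.~P. Coiculescu and S.~Palasek. Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data. Preprint, 2025.

\bibitem{CET} P.~Constantin, W.~E, and E.~S. Titi. Onsager's conjecture on the energy conservation for solutions of Euler's equation. {\it Comm. Math. Phys.} 165 (1994) 207--209.

\bibitem{DL} R.~J. DiPerna and P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. {\it Invent. Math.} 98 (1989) 511--547.

\bibitem{GHZ} R.~T. Glassey, J.~K. Hunter, and Y.~Zheng. Singularities of a variational wave equation. {\it J. Differential Equations} 129 (1996) 49--78.

\bibitem{GH} K.~Grunert and H.~Holden. Uniqueness of conservative solutions for the Hunter--Saxton equation. {\it Res. Math. Sci.} 9 (2022), Paper No.~19.

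\bibitem{HKM} T.~J.~R. Hughes, T.~Kato, and J.~E. Marsden. Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity. {\it Arch. Rational Mech. Anal.} 63 (1977) 273--294.

\bibitem{HS} J.~K. Hunter and R.~Saxton. Dynamics of director fields. {\it SIAM J. Appl. Math.} 51 (1991) 1498--1521.

\bibitem{JMR} J.-L. Joly, G.~M\'etivier, and J.~Rauch. Resonant one dimensional nonlinear geometric optics. {\it J. Funct. Anal.} 114 (1993) 106--231.

\bibitem{M} A.~Majda. {\it Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables.} Springer-Verlag, New York, 1984.

\bibitem{MR} A.~Majda and R.~Rosales. Resonantly interacting weakly nonlinear hyperbolic waves. I. A single space variable. {\it Stud. Appl. Math.} 71 (1984) 149--179.

\bibitem{T} L.~Tartar. Compensated compactness and applications to partial differential equations. In {\it Nonlinear Analysis and Mechanics: Heriot--Watt Symposium, Vol.~IV}, Pitman, 1979, 136--212.

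\bibitem{Y} V.~I. Yudovich. Non-stationary flows of an ideal incompressible fluid. {\it Zh. Vychisl. Mat. i Mat. Fiz.} 3 (1963) 1032--1066.

\bibitem{ZZ10} P.~Zhang and Y.~Zheng. Conservative solutions to a system of variational wave equations of nematic liquid crystals. {\it Arch. Ration. Mech. Anal.} 195 (2010) 701--727.

\bibitem{ZZ12} P.~Zhang and Y.~Zheng. Energy conservative solutions to a one-dimensional full variational wave system. {\it Comm. Pure Appl. Math.} 65 (2012) 683--726.

\end{thebibliography}
\end{document}
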